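\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\KHM}{\mathit{KHM}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\spinc}{spin$^c$\ }
\newcommand{\Step}[1]{\medskip\noindent\textit{Step #1.}}

\title{Monopoles and Knot Surgery:\\ A Symplectic Obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{1}

\begin{abstract}
We construct a closed symplectic 4-manifold $X$ with fundamental group $\Z$ and a symplectic torus in $X$ such that, for every knot $K$, the Fintushel--Stern manifold $X_K$ is homeomorphic to $X$, and is symplectic if and only if $K$ is fibered. As a consequence, the homeomorphism type of a 4-manifold and the Seiberg--Witten invariants of all its finite covers do not decide whether it is symplectic.

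The proof compares two descriptions of the map induced on monopole Floer homology by a long piece of the infinite cyclic cover. Excision along tori shows that this map is an automorphism of the top knot Floer group of $K$. A symplectic form forces it to have rank at most one.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\subsection{An Overview}
Let $T$ be a homologically essential torus of square zero in a closed 4-manifold $X$. Fintushel and Stern \cite{FS} associate to a knot $K\subset S^3$ the manifold $X_K$ obtained by replacing $T\times D^2$ with $S^1\times (S^3\setminus N(K))$, the longitude of $K$ taking the place of $\partial D^2$. They observed that $X_K$ is symplectic if $X$ and $T$ are symplectic and $K$ is fibered. The converse is a well-known problem; see \cite{Ni17}.

\begin{conjecture}\label{conj}
If $X_K$ admits a symplectic form, then $K$ is fibered.
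\end{conjecture}

Knot surgery multiplies the Seiberg--Witten invariant by the Alexander polynomial $\Delta_K$. Together with Taubes' constraints \cite{Ta94,Ta95}, this excludes the knots for which $\Delta_K$ is not monic \cite{FS}. The full conjecture is known for $T^2\times S^2$, by the theorem of Friedl--Vidussi \cite{FV} on products $S^1\times N$, and for torus bundles over surfaces, by Ni \cite{Ni17}. In these cases $\pi_1(X_K)$ retains much of the knot group, and the proofs apply Taubes' constraints to the resulting finite covers.

The main use of knot surgery, however, is to change a smooth structure on a \emph{fixed} topological manifold. Then the knot group is killed in $X_K$, and those covers do not exist. To our knowledge, no knot with monic Alexander polynomial has been shown to give a non-symplectic $X_K$ in this situation. In this paper we give an example of this kind for which Conjecture \ref{conj} holds for all knots.

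Our starting point is the gluing theory of Wang \cite{Wang}. Its key idea, which has its roots in Floer's excision theorem \cite{BD,KS}, is to twist monopole Floer homology by a class that is non-zero on a torus. The Floer homology of $T^3$ then has rank one, so cutting and regluing a cobordism along the torus changes its map only by an invertible scalar. The twisted groups still contain knot Floer homology and still detect fibrations. We use this idea to kill the fundamental group of a 3-manifold, by fiber sums along tori, without losing any of its Floer homology.

\subsection{Summary of Results}

\begin{theorem}\label{main}
There exist a closed symplectic 4-manifold $X$ and a symplectic torus $T\subset X$ of square zero such that, for every knot $K\subset S^3$,
\begin{enumerate}
\item $X_K$ is homeomorphic to $(S^1\times S^3)\,\#\,2K3\,\#\,2(S^2\times S^2)$;
\item $X_K$ admits a symplectic form if and only if $K$ is fibered.
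\end{enumerate}
\end{theorem}

No condition is placed on the symplectic form in (2).

\begin{corollary}\label{covers}
Let $K$ be a non-trivial knot with $\Delta_K=1$. The natural degree-one map $X_K\to X$ identifies the Seiberg--Witten invariants of all corresponding finite covers. The two manifolds are homeomorphic, $X$ is symplectic, and $X_K$ is not.
\end{corollary}

\begin{corollary}\label{unknot}
The manifold $X_K$ is diffeomorphic to $X$ if and only if $K$ is the unknot.
\end{corollary}

\subsection{A Constraint on Symplectic 4-Manifolds}
The obstruction behind Theorem \ref{main} is a general one. Let $X$ be any closed connected oriented 4-manifold and $Y\subset X$ a closed connected oriented non-separating 3-manifold. Cutting along $Y$ gives a cobordism $W:Y\to Y$. Write $W_k$ for the composite of $k$ copies of $W$. For a \spinc structure $\s$ on $X$ with $c_1(\s|_Y)$ non-torsion, and a 1-cycle $\eta\subset Y$, let
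\[
r_k(\s,\eta)
\]
be the rank of the endomorphism of $\HM(Y,\s|_Y;\Gamma_\eta)$ induced by $W_k$ with the pull-back of $\s$. The coefficients are specified in Section \ref{review}.

\begin{theorem}\label{constraint}
Suppose that $b_1(W)=0$ and that $\omega$ is a symplectic form on $X$, compatible with the orientation, with canonical \spinc structure $\s_\omega$. Let $\s$ and $\eta$ be as above.
\begin{enumerate}
\item If $r_k(\s,\eta)>0$ for infinitely many $k$, then $c_1(\s)\cdot[\omega]\geq c_1(\s_\omega)\cdot[\omega]$.
\item If $\s=\s_\omega$, then $r_k(\s,\eta)\leq 1$ for all sufficiently large $k$.
\end{enumerate}
\end{theorem}

The Seiberg--Witten invariants of the cyclic covers of $X$ are graded traces of cobordism maps, in which even and odd generators can cancel. Theorem \ref{constraint} is a version of Taubes' constraints for ranks, where no cancellation occurs.

\subsection{Relations with Earlier Work}
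The idea of testing knot surgery against the Floer homology of a non-separating hypersurface is due to Levine--Lidman--Piccirillo \cite{LLP}. They showed that knots with $\Delta_K=1$ can change a smooth structure when $b_1>0$, and our examples are in the same spirit as theirs. Theorem \ref{constraint} (1) is analogous to Kronheimer's results for $S^1\times N$ \cite{Kr}. The analysis in Part 3 uses the perturbation of Taubes \cite{Ta94,Ta95}, periodic ends as in \cite{Ta87}, and methods developed for conical symplectic ends by Kronheimer--Mrowka \cite{KM97} and Mrowka--Rollin \cite{MR}. The new ingredients are Theorem \ref{constraint} and the computation for a single \spinc structure in Theorem \ref{iso}.

\subsection{A Remark on the Simply Connected Case}
Our argument needs an infinite cyclic cover. It does not prove Conjecture \ref{conj} for every $X$. In particular, it says nothing about simply connected manifolds such as the $K3$ surface.

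\subsection{Organization}
Section \ref{review} collects the properties of cobordism maps that we use. The manifolds $X_K$ are constructed in Section \ref{construction}, and their cobordism maps are computed in Section \ref{computation}. The two parts of Theorem \ref{constraint} are proved in Sections \ref{energy} and \ref{factor}. Section \ref{final} contains the proofs of Theorem \ref{main} and its corollaries.

\part{Excision and Knot Surgery}

In this part we construct $X_K$ and show that, for eight \spinc structures, the rank $r_k$ is at least that of the top knot Floer group of $K$. The main result is Theorem \ref{iso}.

\section{Review of Cobordism Maps}\label{review}

Let $\Lambda$ be the field of fractions of the group ring $\mathbb{F}_2[\R]$, whose elements are finite sums of monomials $t^r$, $r\in\R$. The highest exponent extends to a function $\deg:\Lambda\to\R\cup\{-\infty\}$. It is additive on products and satisfies $\deg(x+y)\leq\max(\deg x,\deg y)$.

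Let $Y$ be a closed connected oriented 3-manifold with a non-torsion \spinc structure $\ft$. Fix a metric and a small admissible perturbation $\mathfrak q$ of the Chern--Simons--Dirac functional \cite{KM}. The critical points are then irreducible, non-degenerate and finite in number. For a 1-cycle $\eta$, they generate over $\Lambda$ a complex with homology $\HM(Y,\ft;\Gamma_\eta)$; see \cite[Section 2.2]{KS}.

Let $V:Y\to Y$ be a connected cobordism, $\s$ a \spinc structure restricting to $\ft$ at both ends, and $\nu$ a relative 2-cycle from $\eta$ to $\eta$. Attach cylindrical ends to $(V,\nu)$. A solution of the perturbed Seiberg--Witten equations is called \emph{rigid} if it lies in a zero-dimensional moduli space. The map $\HM(V,\s,\nu)$ is induced by the matrix
\begin{equation}\label{matrix}
m(\fa,\fb)=\sum_{\gamma}t^{\nu(\gamma)},\qquad \nu(A,\Phi)=\frac{i}{2\pi}\int_\nu F_{A^t},
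\end{equation}
where $\gamma$ runs over the rigid solutions with limits $\fa$ and $\fb$. We use three standard properties.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} There are finitely many rigid solutions, even when $\s$ varies. The map $\HM(V,\s,\nu)$ does not depend on the metric and perturbation on $V$, and the perturbation may include a compactly supported self-dual form \cite[Sections 24, 25, 27.3]{KM}. Adding a closed 2-cycle $z$ to $\nu$ multiplies the map by $t^{\langle c_1(\s),z\rangle}$, so its rank is independent of $\nu$.

\item\label{F2} If $V$ is a composite of cobordisms, then $\HM(V,\s,\nu)$ is also induced by counting strings of rigid solutions on the pieces, with matching limits, whose concatenation carries $\s$. The weight of a string is the product of the weights of its terms. This is the composition law \cite[Section 26.1]{KM}, before the sum over $\s$ is taken: the parametrized moduli space in its proof is a disjoint union over \spinc structures on $V$.

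\item\label{F3} If $\HM(V,\s,\nu)\neq0$, then $|\langle c_1(\s),S\rangle|\leq 2h-2$ for every closed connected oriented surface $S\subset V$ of genus $h\geq1$ and square zero. This is the adjunction inequality, obtained by stretching the neck along $S^1\times S$ as in \cite[Section 40]{KM}.
\end{enumerate}

We also need the gluing formula along tori. Let $E$ be the complement of a neighborhood of a regular fiber in an elliptic $K3$ surface with a section and a cusp fiber. It is simply connected.

\begin{theorem}[{\cite[Section 2.6]{KS}}]\label{excision}
Suppose that $\langle c_1(\ft),\Sigma\rangle=2g(\Sigma)-2>0$ for a connected surface $\Sigma\subset Y$. Let $V'$ be obtained from $V$ by replacing with $E$ a neighborhood of a square-zero torus that meets $\nu$ transversely once. Let $\nu'$ be any extension over $E$ of the remaining part of $\nu$. Then
\[
\sum_{\s'}\HM(V',\s',\nu')=(t-t^{-1})^2\sum_{\s}\HM(V,\s,\nu).
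\]
\end{theorem}

Indeed, it is shown there that cutting along a 3-torus and attaching two copies of $T^2\times D^2$ divides the map by $(t-t^{-1})^2$. Here the result of this operation is $V\sqcup K3$, and the invariant of $K3$ is $1$ for every 2-cycle. The formula rests on the same two facts as the gluing theorem in \cite[Section 3]{Wang}: the twisted Floer homology of $T^3$ has rank one, and the invariant of $T^2\times D^2$ is $(t-t^{-1})^{-1}$.

\section{The Manifolds $X_K$}\label{construction}

\subsection{The Construction}
Let $P$ be the 2-torus with coordinates $(x,y)$. Let $\ell_1,\ell_2\subset P$ be the two coordinate circles, and let $D$ be a small disk, with center $p$, disjoint from them. In $T^4=(\R/2\Z)\times P\times S^1$, with coordinates $(s,x,y,\theta)$, consider the disjoint tori
\[
T_1=\{1\}\times \ell_1\times S^1,\qquad T_2=\{2\}\times \ell_2\times S^1,\qquad T=(\R/2\Z)\times\{p\}\times S^1 .
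\]
They are symplectic for the form $d\theta\wedge(ds+dx+dy)+dx\wedge dy$. Define $X$ to be the symplectic sum \cite{Go} of $T^4$ with two $K3$ surfaces along $T_1$ and $T_2$. We use the product framings, and we identify $\ell_i$ and $S^1$ with the two vanishing cycles of the cusp.

For a knot $K$ of genus $g$, put
\[
Y=\big((P\setminus D)\times S^1\big)\cup\big(S^3\setminus N(K)\big),
\]
where $S^1$ is glued to the meridian and $\partial D$ to the longitude. Then $X_K$ is the sum of $(\R/2\Z)\times Y$ with two $K3$ surfaces along $T_1$ and $T_2$. We keep the names $T,T_1,T_2$ for parallel copies of these tori in $X_K$, and for their Poincar\'e duals.

The manifold $Y$ has the homology of $T^3$. A basis of $H_2(Y)$ is given by $\ell_1\times S^1$, $\ell_2\times S^1$ and the surface $\Sigma$ of genus $g+1$ formed from $P\setminus D$ and a minimal Seifert surface. Cutting $Y$ along $\ell_1\times S^1$ gives the exterior of the union of $K$ and a meridian, which is the manifold used in \cite{Wang} to recover knot Floer homology.

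We embed $Y$ in $X_K$ at $s=1/2$ and let $W$ be the resulting cobordism. The curves $\ell_1,\ell_2$ and $S^1$ normally generate $\pi_1(Y)$. Since $\pi_1(E)=1$, van Kampen's theorem gives
\[
\pi_1(W)=\pi_1(W_k)=1,\qquad \pi_1(X_K)=\Z .
\]
In particular, \spinc structures on $Y$, $W_k$ and $X_K$ are determined by $c_1$.

\begin{lemma}\label{topology}
The manifold $X_K$ has $b^+=8$ and the homeomorphism type stated in Theorem \ref{main}. Its Seiberg--Witten invariant is
\begin{equation}\label{SW}
\pm\,\Delta_K(e^{2T})\,(e^{T_1}-e^{-T_1})^2\,(e^{T_2}-e^{-T_2})^2,
\end{equation}
where $\Delta_K$ is symmetrized.
\end{lemma}

\begin{proof}
The exterior of the three tori in $T^4$ is $S^1$ times the exterior of the Borromean rings. By \cite{MT}, its relative invariant is
\[
(e^{T}-e^{-T})(e^{T_1}-e^{-T_1})(e^{T_2}-e^{-T_2}),
\]
and that of $S^1\times(S^3\setminus N(K))$ is $\Delta_K(e^{2T})/(e^T-e^{-T})$. The $i$-th copy of $E$ contributes $e^{T_i}-e^{-T_i}$. Taubes' product formula \cite{Ta01} gives \eqref{SW}.

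Basic classes are characteristic, and these are divisible by $2$, so the intersection form is even. We have $\chi=48$ and $\sigma=-32$, hence $b_2=48$ and $b^+=8$. By \cite{HT}, a closed oriented 4-manifold with $\pi_1=\Z$ and $b_2-|\sigma|\geq6$ is homeomorphic to the connected sum of $S^1\times S^3$ with a simply connected manifold. Freedman's classification \cite{Fr} identifies the latter.
\end{proof}

\subsection{Statements}
Assume from now on in this part that $g\geq1$. Orient $T,T_1,T_2$ in any of the eight possible ways, and orient $\Sigma$ so that $T\cdot\Sigma=1$. Let $\s_+$ be the \spinc structure on $X_K$ with
\[
c_1(\s_+)=2gT+2T_1+2T_2,
\]
and put $\ft=\s_+|_Y$. Then $\langle c_1(\ft),\Sigma\rangle=2g(\Sigma)-2>0$.

Let $\ell_i'\subset P\setminus D\subset\Sigma$ be a parallel copy of $\ell_i$. Orient these circles so that $(\R/2\Z)\times\ell_2'$ meets $T_1$ positively and $(\R/2\Z)\times\ell_1'$ meets $T_2$ positively. Set
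\[
\eta=\ell_1'+\ell_2',\qquad H=\HM(Y,\ft;\Gamma_\eta).
\]

\begin{proposition}\label{detect}
We have $\dim_\Lambda H\geq1$. If $K$ is not fibered, then $\dim_\Lambda H\geq2$.
\end{proposition}

\begin{proof}
Let $\HM(Y|\Sigma)$ denote the sum of the Floer groups over the \spinc structures with $\langle c_1,\Sigma\rangle=2g(\Sigma)-2$. By the adjunction inequality for the tori $\ell_i\times S^1$, only $\ft$ contributes. The pair $(Y,\Sigma)$ is a closure of the sutured complement of a minimal Seifert surface, so $\HM(Y|\Sigma;\Z)$ is the top group $\KHM(K,g)$ of \cite{KS}. The rank of this group is positive, and equals $1$ only if $K$ is fibered \cite[Section 6]{KS}. This also follows from \cite{Ni07} and the comparison with Heegaard Floer homology \cite{Le,KLT}.

Since $\eta$ lies on $\Sigma$, the group with local coefficients over $\Z[\R]$ is $\HM(Y|\Sigma;\Z)\otimes\Z[\R]$, by \cite[Corollary 3.4]{KS}. Reduction modulo $2$ cannot raise the rank of the differential. Hence $\dim_\Lambda H\geq\operatorname{rank}\KHM(K,g)$.
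\end{proof}

\begin{theorem}\label{iso}
For every $k\geq2$, the cobordism $W_k$ with the pull-back of $\s_+$ induces an automorphism of $H$. Thus $r_k(\s_+,\eta)=\dim_\Lambda H$.
\end{theorem}

\section{Proof of Theorem \ref{iso}}\label{computation}

Excision computes the sum of the maps over all \spinc structures on $W_k$. We shall isolate the term of $\s_+$ by comparing degrees in high powers.

\subsection{Surfaces in $W_k$}
The cobordism $W_k$ is obtained from $[\frac12,2k+\frac12]\times Y$ by replacing neighborhoods of the tori
\[
T_j=\{j\}\times\ell_j\times S^1,\qquad 1\leq j\leq 2k,
\]
with copies $E_j$ of $E$. Here the index of $\ell_j$ and $\ell_j'$ is read modulo $2$. In $E_j$, the curves $\ell_j$ and $S^1$ bound vanishing disks of framing $-1$, and the meridian $\mu_j$ of $T_j$ bounds a punctured section of framing $-2$. This gives two families of embedded spheres.
\begin{itemize}
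\item For $1\leq j\leq 2k-1$, cap the cylinder $[j,j+1]\times(\ell_1\cap\ell_2)\times S^1$ with vanishing disks in $E_j$ and $E_{j+1}$. The result is a sphere $R_j$ of square $-2$. It meets the rim torus $\ell_j\times\mu_j$ once.
\item For $2\leq j\leq 2k-1$, the cylinder $[j-1,j+1]\times\ell_{j+1}'$ meets $T_j$ once. Fill this puncture with the section in $E_j$, and cap the ends with vanishing disks in $E_{j-1}$ and $E_{j+1}$. The result is a sphere $S_j$ of square $-4$. It meets a parallel copy of $T_j$ once, positively.
\end{itemize}

Smoothing the union of $R_j$ and the rim torus gives a torus of square zero. Smoothing the union of $S_j$ and two parallel copies of $T_j$ gives a surface of genus $2$ and square zero. Apply \ref{F3} to these surfaces, to the rim torus and to $T_j$. Any $\s$ that induces a non-zero map then satisfies
\begin{equation}\label{adj}
\langle c_1(\s),R_j\rangle=0,\qquad \langle c_1(\s),S_j\rangle\in\{-2,0,2\}.
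\end{equation}

\begin{lemma}\label{span}
The group $H_2(W_k;\Q)$ is spanned by the homology of the incoming copy of $Y$, the groups $H_2(E_j)$, and the spheres $R_j$ and $S_j$.
\end{lemma}

\begin{proof}
Let $O=W_k\setminus\bigcup_j E_j$, the exterior of the tori in $I\times Y$. Consider the exact sequence of the pair $(I\times Y,O)$. It shows that $H_2(O)$ is spanned by the incoming $H_2(Y)$ and the rim tori, which lie in the $E_j$. It also shows that $H_1(O)$ has rank $2k+3$, since closed surfaces in $I\times Y$ have zero intersection with each $T_j$.

By the Mayer--Vietoris sequence, the quotient of $H_2(W_k)$ by the images of $H_2(O)$ and the $H_2(E_j)$ is the kernel of the surjection
\[
\bigoplus_j H_1(\partial E_j)\to H_1(O).
\]
This kernel has rank $6k-(2k+3)=4k-3$. The sphere $R_j$ maps to the difference of the $S^1$-factors of $\partial E_j$ and $\partial E_{j+1}$. Among our spheres, $S_j$ is the only one whose image involves $\mu_j$. So the images of these $(2k-1)+(2k-2)$ spheres are linearly independent.
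\end{proof}

Call a \spinc structure on $W_k$ \emph{allowed} if it restricts to $\ft$ at both ends and its first Chern class vanishes on every $H_2(E_j)$. The pull-back of $\s_+$ is allowed, and its Chern class is $0$ on each $R_j$ and $2$ on each $S_j$. Lemma \ref{span} and \eqref{adj} give the following.

\begin{corollary}\label{loss}
If $\s\neq\s_+$ is allowed and induces a non-zero map, then $\langle c_1(\s),S_j\rangle\leq0$ for some $j$.
\end{corollary}

\subsection{A Degree Estimate}
Let $\nu_k\subset W_k$ be the cycle $[\frac12,2k+\frac12]\times\eta$, with its punctures filled by the sections. Abbreviate
\[
f_{k,\s}=\HM(W_k,\s,\nu_k):H\to H .
\]
Fix a basis of $H$, and define the degree of an endomorphism to be the largest degree of a matrix entry.

\begin{lemma}\label{degree}
There is a constant $C$, independent of $k\geq2$ and $\s$, such that
\[
\deg f_{k,\s}\leq C+\sum_{j=2}^{2k-1}\langle c_1(\s),S_j\rangle .
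\]
\end{lemma}

\begin{proof}
For each $j$, cut the cylinder over $\ell_j'$ at $s=j$ and insert the vanishing disk twice, with opposite orientations. This writes
\[
\nu_k=\nu^-+\sum_{j=2}^{2k-1}S_j+\nu^+,
\]
where $\nu^-$ and $\nu^+$ are fixed chains in the first and last copies of $W$. By \ref{F1}, it suffices to bound the degree of $\HM(W_k,\s,\nu^-+\nu^+)$.

Compute this map by \ref{F2}, with the same metric and perturbation on each copy of $W$. The weight of a string depends only on its first and last terms, and there are finitely many possibilities for these. Hence the entries of the chain map have uniformly bounded degree. The map on homology is obtained by composing the chain map with a fixed inclusion of $H$ into the complex and a fixed projection back to $H$. This adds at most a constant to the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Put $\lambda=(t-t^{-1})^{4k}$, so that $\deg\lambda=4k$. For any $z\in\bigoplus_jH_2(E_j)$, apply Theorem \ref{excision} $2k$ times to the cycle $\nu_k+z$. The product cobordism induces the identity, so
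\[
\sum_\s t^{\langle c_1(\s),z\rangle}f_{k,\s}=\lambda\cdot\mathrm{Id}.
\]
Distinct characters of $\bigoplus_jH_2(E_j)$ are linearly independent over $\Lambda$. Taking the coefficient of the trivial character gives
\[
f_{k,\s_+}+h=\lambda\cdot\mathrm{Id},\qquad\text{where}\quad h=\sum_{\s\neq\s_+\text{ allowed}}f_{k,\s}.
\]

Suppose that $f_{k,\s_+}$ kills a non-zero vector $v$. Then $h^nv=\lambda^nv$, so
\[
\deg h^n\geq 4kn\qquad\text{for all }n\geq1 .
\]
On the other hand, the composition law writes $h^n$ as a sum of maps $f_{nk,\s}$. In each of them, $\s$ restricts on each of the $n$ copies of $W_k$ to a structure as in Corollary \ref{loss}. So $\langle c_1(\s),S_j\rangle\leq0$ for at least $n$ indices $j$. If $f_{nk,\s}\neq0$, the remaining values are at most $2$, by \eqref{adj}. Lemma \ref{degree} now gives
\[
\deg h^n\leq C+4kn-2n .
\]
This is a contradiction for large $n$. Hence $f_{k,\s_+}$ is invertible.
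\end{proof}

\part{Monopoles and Symplectic Forms}

In this part we prove Theorem \ref{constraint} and then the main theorem. In Sections \ref{energy} and \ref{factor}, $(X,\omega,Y,\s)$ is arbitrary, subject to the hypotheses of Theorem \ref{constraint}. For the canonical \spinc structure and Taubes' perturbation, we show that every rigid solution on $W_k$ is close to one and the same configuration away from the ends. The two ends therefore decouple.

\section{Energy Estimates}\label{energy}

\subsection{The Equations}
Choose a metric on $X$ compatible with $\omega$. The canonical \spinc structure has a unit spinor $\Phi_0$ with $\rho(\omega)\Phi_0=-2i\Phi_0$, and a unique \spinc connection $A_0$ for which $\nabla_{A_0}\Phi_0$ is orthogonal to $\Phi_0$. Since $d\omega=0$, we have $D_{A_0}\Phi_0=0$ \cite{Ta94}. Write
\[
\gamma_0=(A_0,\Phi_0),\qquad F_0=F_{A_0^t},\qquad \mathcal R=\tfrac14\mathrm{scal}+\tfrac12\rho(F_0^+).
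\]
After multiplying $\omega$ and the metric by a large constant, we may assume that $|\nabla_{A_0}\Phi_0|$ and $|\mathcal R|$ are at most $\delta$, where $\delta>0$ is a sufficiently small universal constant.

Let $W^j$, $j\in\Z$, be the consecutive copies of $W$ in the infinite cyclic cover $\tilde X$. We compute the map of $W_k$ on the manifold
\[
N_k=Z^-\cup W^1\cup\dots\cup W^k\cup Z^+,\qquad Z^-=(-\infty,0]\times Y,\quad Z^+=[0,\infty)\times Y .
\]
Let $s$ be the first coordinate on $Z^\pm$. The data on $Z^\pm$ are independent of $k$ and are chosen as follows.
\begin{itemize}
\item For $|s|\leq1$, they agree with those of a collar in $\tilde X$.
\item For $|s|\geq2$, the metric is a product.
\item The abstract perturbations of \cite[Section 24.1]{KM} are supported in $|s|>2$. They consist of $\mathfrak q$, cut off in the collars $2<|s|<3$, and of auxiliary terms in these collars that achieve transversality.
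\end{itemize}
Let $\psi$ equal $1$ on all $W^j$ and for $|s|\leq1$, and vanish for $|s|\geq2$. Apart from the abstract perturbations, the equations are
\begin{equation}\label{eq}
\tfrac12\rho(F_{A^t}^+)-(\Phi\Phi^*)_0=\psi\cdot\big(\tfrac12\rho(F_0^+)-(\Phi_0\Phi_0^*)_0\big),\qquad D_A\Phi=0 .
\end{equation}
The right-hand side of the first equation comes from a compactly supported self-dual form, so \ref{F1} applies.

Write $\s=\s_\omega\otimes L$. Set $\kappa=0$ if $L$ is trivial, and $\kappa=1$ otherwise. Where $\psi=1$, write $A=A_0\otimes B$ and $\Phi=\alpha\Phi_0+\beta$, with $\alpha$ a section of $L$ and $\beta$ orthogonal to $\Phi_0$. Let $G$ be the curvature of $B$. The first equation then reads
\begin{equation}\label{curv}
\rho(G^+)=(\Phi\Phi^*)_0-(\Phi_0\Phi_0^*)_0 .
\end{equation}
Define
\[
u=|\nabla_B\alpha|^2+|\nabla_A\beta|^2+(1-|\Phi|^2)^2+|\beta|^2,\qquad e_j=\int_{W^j}\big(u+|G|^2\big).
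\]
Below, $C$ and $c$ denote positive constants that depend neither on $k$ nor on the solution.

Where $\psi=1$, the Weitzenb\"ock formula gives $\Delta|\Phi|^2+|\Phi|^4\leq C|\Phi|^2$. Let $\psi_1$ be a cut-off function supported in this region and equal to $1$ on all $W^j$. The maximum principle for $\psi_1^2|\Phi|^2$, followed by \eqref{curv}, shows that
\begin{equation}\label{sup}
|\Phi|\leq C\quad\text{and}\quad |G^+|^2\leq Cu\qquad\text{on }W^1\cup\dots\cup W^k .
\end{equation}

\subsection{The Local Inequality}
Fix $\vartheta:W\to[0,1]$, equal to $0$ near the incoming boundary and to $1$ near the outgoing boundary. For $1\leq p<q\leq k$, let $\zeta=\zeta_{pq}$ be $\vartheta$ on $W^p$, $1-\vartheta$ on $W^q$, $1$ in between, and $0$ elsewhere. The next lemma is the main use of the hypothesis $b_1(W)=0$.

\begin{lemma}\label{flux}
For any 1-form $a$ and any closed 2-form $\Theta$ on $W^p\cup\dots\cup W^q$,
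\[
\Big|\int\zeta\,da\wedge\Theta\Big|\leq C\sum_{j=p,q}\|da\|_{L^2(W^j)}\|\Theta\|_{L^2(W^j)} .
\]
\end{lemma}

\begin{proof}
The integral equals $-\int d\zeta\wedge a\wedge\Theta$, and $d\zeta$ is supported in the interiors of $W^p$ and $W^q$. Since $b_1(W)=0$, Hodge theory writes $a=b+df$ on each of these, with $\|b\|_{L^2_1}\leq C\|da\|_{L^2}$. The term $df$ contributes zero by Stokes' theorem.
\end{proof}

We have $G=G_0+da$, where $G_0$ is pulled back from $X$ and is zero if $\kappa=0$. So for a fixed closed form $\Theta$ pulled back from $X$,
\begin{equation}\label{period}
\Big|\int\zeta\,iG\wedge\Theta-2\pi(q-p)\,c_1(L)\cdot[\Theta]\Big|\leq C\big(\kappa+\sqrt{e_p}+\sqrt{e_q}\big).
\end{equation}

\begin{lemma}\label{local}
Every solution satisfies
\[
\tfrac12\int\zeta u\leq 2\pi(q-p)\,c_1(L)\cdot[\omega]+C\big(\kappa+\sqrt{e_p}+\sqrt{e_q}\big).
\]
\end{lemma}

\begin{proof}
This is Taubes' argument with a cut-off function. Let $\mathcal H=\nabla_A^*\nabla_A+\mathcal R$. The Dirac equation gives
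\begin{equation}\label{weitz}
\mathcal H\Phi+\rho(G^+)\Phi=0 .
\end{equation}
From \eqref{curv} we read off
\[
\langle\rho(G^+)\Phi,\Phi\rangle=\tfrac12\big(|\Phi|^4-|\alpha|^2+|\beta|^2\big),\qquad *(iG\wedge\omega)=\tfrac12\big(1-|\alpha|^2+|\beta|^2\big).
\]
The sum of these two functions is $\frac12(1-|\Phi|^2)^2+2|\beta|^2$. Pairing \eqref{weitz} with $\zeta\Phi$ therefore gives
\begin{equation}\label{paired}
\operatorname{Re}\int\zeta\langle\mathcal H\Phi,\Phi\rangle+\int\zeta\Big(\tfrac12(1-|\Phi|^2)^2+2|\beta|^2\Big)=\int\zeta\,iG\wedge\omega .
\end{equation}

Since $D_{A_0}\Phi_0=0$, we have $(\nabla_{A_0}^*\nabla_{A_0}+\mathcal R)\Phi_0=0$, and so
\[
\mathcal H(\alpha\Phi_0)=(\nabla_B^*\nabla_B\alpha)\Phi_0-2\operatorname{tr}(\nabla_B\alpha\otimes\nabla_{A_0}\Phi_0).
\]
The last term is orthogonal to $\Phi_0$, and its norm is at most $2\delta|\nabla_B\alpha|$. Now expand $\langle\mathcal H\Phi,\Phi\rangle$ and integrate by parts, moving $\mathcal H$ onto $\alpha\Phi_0$ in both cross terms. Using \eqref{sup} for the terms with $d\zeta$, we find that the first term of \eqref{paired} is at least
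\[
\int\zeta\big(|\nabla_B\alpha|^2+|\nabla_A\beta|^2-4\delta|\nabla_B\alpha||\beta|-\delta|\beta|^2\big)-C\int|d\zeta|\sqrt u .
\]
For $\delta\leq1/8$, the left-hand side of \eqref{paired} is thus at least $\frac12\int\zeta u-C(\sqrt{e_p}+\sqrt{e_q})$. Finally, apply \eqref{period} with $\Theta=\omega$.
\end{proof}

\subsection{The Global Bound}
In this subsection $\zeta=\zeta_{1k}$ and $F=F_{A^t}$. Let $N_k^0\subset N_k$ be the complement of the two cylinders $|s|>3$. Let $\mathcal D\geq0$ be the total drop of the perturbed Chern--Simons--Dirac functional along these cylinders, and put
\[
\mathcal E=\mathcal D+\int_{N_k^0}(1-\zeta)\big(|F|^2+|\nabla_A\Phi|^2+|\Phi|^4\big).
\]

\begin{proposition}\label{global}
Every rigid solution on $N_k$ satisfies
\[
\mathcal E+\sum_{j=1}^ke_j\leq C(1+\kappa k).
\]
\end{proposition}

\begin{proof}
Write $\Xi=1+\kappa k+\sqrt{e_1}+\sqrt{e_k}$.

\Step{1} Integrate the pointwise identity behind the energy formula \cite[Section 4.5]{KM} against the weight $1-\zeta$. In $N_k^0$, this weight is supported on two compact pieces that do not depend on $k$. The right-hand side of \eqref{eq} is bounded there. The abstract perturbations lie where the weight is $1$, and are absorbed as in \cite[Lemma 24.5.1]{KM}. The weight creates one new term, bounded by $C\int|d\zeta||\Phi||\nabla_A\Phi|$, and hence by $C\Xi$. Adding the topological energy of the two cylinders, we obtain
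\begin{equation}\label{caps}
c\,\mathcal E\leq\int_{N_k}(1-\zeta)F\wedge F+C\Xi .
\end{equation}

\Step{2} By the Atiyah--Patodi--Singer theorem, the index of a solution is
\[
-\frac1{16\pi^2}\int_{N_k}F\wedge F-\frac k4\big(2\chi(X)+3\sigma(X)\big),
\]
plus a constant that depends only on its two limits and the data on $Z^\pm$. There are finitely many critical points, and $2\chi(X)+3\sigma(X)=c_1(\s_\omega)^2$. For a rigid solution it follows that
\[
\Big|\int_{N_k}F\wedge F-\int\zeta\,F_0\wedge F_0\Big|\leq C .
\]

\Step{3} On the support of $\zeta$ we have $F=F_0+2G$. Since $G$ is imaginary, $*(G\wedge G)=|G^-|^2-|G^+|^2$. Steps 1 and 2 now give
\[
c\,\mathcal E+4\int\zeta|G^-|^2\leq4\int\zeta|G^+|^2+4\Big|\int\zeta\,G\wedge F_0\Big|+C\Xi .
\]
By Lemma \ref{local}, $\int\zeta u\leq C\Xi$. By \eqref{sup} and \eqref{period}, the whole right-hand side above is then at most $C\Xi$. On $W^1$ and $W^k$ we also have $u+|G|^2\leq C(1+|F|^2+|\nabla_A\Phi|^2)$. Therefore
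\[
\mathcal E+\sum_je_j\leq C\big(1+\kappa k+\sqrt{e_1}+\sqrt{e_k}\big),
\]
and the square roots can be absorbed on the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{constraint} (1)]
If $r_k(\s,\eta)>0$, there is a rigid solution on $N_k$. Lemma \ref{local} and Proposition \ref{global} give
\[
0\leq2\pi(k-1)\,c_1(L)\cdot[\omega]+C\sqrt k .
\]
This holds for infinitely many $k$, so $c_1(L)\cdot[\omega]\geq0$. It remains to recall that $c_1(\s)=c_1(\s_\omega)+2c_1(L)$.
\end{proof}

\section{Decoupling the Ends}\label{factor}

Throughout this section $\s=\s_\omega$. Thus $\kappa=0$, $A=A_0+a$ and $G=da$. Configurations are measured in the Sobolev norm $L^2_5$.

\subsection{Decay Towards the Middle}

\begin{lemma}\label{decay}
For all sufficiently large $n$ and all $k>2n$, every rigid solution $\gamma$ on $N_k$ has $\alpha\neq0$ on $W^{n+1}\cup\dots\cup W^{k-n}$. In the gauge where $\alpha>0$, it satisfies
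\[
\|\gamma-\gamma_0\|^2_{L^2_5(W^{n+1}\cup\dots\cup W^{k-n})}\leq Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{global}, $\sum_j e_j\leq C$. So there are $p<n$ and $q>k-n+1$ with $e_p,e_q\leq C/n$. Take $\zeta=\zeta_{pq}$. Lemma \ref{local} and \eqref{sup} bound $\int\zeta(u+|G^+|^2)$ by $Cn^{-1/2}$. Lemma \ref{flux} with $\Theta=da$ bounds $\int\zeta(|G^-|^2-|G^+|^2)$ by $C/n$. Hence
\begin{equation}\label{tail}
e_n+\dots+e_{k-n+1}\leq Cn^{-1/2}.
\end{equation}

For $n<j\leq k-n$, let $U=W^{j-1}\cup W^j\cup W^{j+1}$ and $e=e_{j-1}+e_j+e_{j+1}$. Since $b_1(U)=0$, there is a gauge on $U$ in which $d^*a=0$ and $\|a\|_{L^2_1}\leq C\sqrt e$. By \eqref{sup}, we then have
\[
\|d\alpha\|_{L^2}+\|\beta\|_{L^2_1}+\big\|1-|\alpha|^2\big\|_{L^2}\leq C\sqrt e .
\]
By the Poincar\'e inequality, a constant gauge transformation achieves $\|\alpha-1\|_{L^2_1}\leq C\sqrt e$.

The difference $\gamma-\gamma_0$ solves a first-order elliptic system with no constant term. Each quadratic term contains a spinor, which is bounded by \eqref{sup}. Interior elliptic estimates therefore give $\|\gamma-\gamma_0\|_{L^2_6(W^j)}\leq C\sqrt e$. For large $n$, the function $\alpha$ is thus uniformly close to $1$, and the gauge transformation $\bar\alpha/|\alpha|$ preserves this bound in $L^2_5$. Sum over $j$ and use \eqref{tail}.
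\end{proof}

\subsection{The Limiting Moduli Spaces}
Let $Q_\gamma$ denote the linearization of the equations at $\gamma$, together with the Coulomb gauge condition at $\gamma$.

\begin{lemma}\label{invert}
The operator $Q_{\gamma_0}:L^2_5\to L^2_4$ on $\tilde X$ is invertible.
\end{lemma}

\begin{proof}
Write $\phi=\alpha\Phi_0+\beta$. The operator sends $(a,\phi)$ to
\[
\big(d^*a-i\operatorname{Im}\alpha,\ \ \rho(d^+a)-(\Phi_0\phi^*+\phi\Phi_0^*)_0,\ \ D_{A_0}\phi+\rho(a)\Phi_0\big).
\]
Identify $a$ with the negative spinor $b=\rho(a)\Phi_0$. Identify the first two components of the target with a positive spinor by applying their sum to $\Phi_0$. We have
\[
D_{A_0}b=\big(d^*a+\rho(d^+a)\big)\Phi_0+O(\delta|a|).
\]
Up to a zeroth-order term of size $O(\delta)$, the operator therefore becomes
\[
(\phi,b)\mapsto(D_{A_0}b-\phi,\ D_{A_0}\phi+b).
\]
This operator is self-adjoint with square $D_{A_0}^2+1$, so its inverse has norm at most $1$ on $L^2$. For small $\delta$, the lemma follows by elliptic regularity.
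\end{proof}

Consider the two manifolds
\[
N^-=Z^-\cup W^1\cup W^2\cup\cdots,\qquad N^+=\cdots\cup W^{-1}\cup W^0\cup Z^+ .
\]
For a critical point $\fa$, let $\M^\pm(\fa)$ be the space of gauge classes of solutions on $N^\pm$ that tend to $\fa$ on the cylindrical end and, in some gauge, differ from $\gamma_0$ by an $L^2_5$ section on the periodic end.

At such a solution $Q_\gamma$ is Fredholm, because its models on both ends are invertible. This is Lemma \ref{invert} on one end and the non-degeneracy of $\fa$ on the other. All solutions are irreducible. The transversality argument of \cite[Section 24.4]{KM} uses only perturbations in the collars and unique continuation, so it applies here. We fix collar perturbations for which the spaces $\M^\pm(\fa)$, and the moduli spaces $\M_k(\fa,\fb)$ on $N_k$ for all $k$, are regular. These are countably many residual conditions. A subscript $0$ denotes the zero-dimensional part.

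Given configurations $\gamma^\pm$ on $N^\pm$ with these asymptotics, define their \emph{splice} $\gamma^-\#_k\gamma^+$ on $N_k$ by cutting off $\gamma^\pm-\gamma_0$ in a middle copy of $W$. There is no gluing parameter, since $\gamma_0$ is irreducible.

\begin{lemma}\label{glue}
Let $\gamma^-\in\M^-(\fa)_0$ and $\gamma^+\in\M^+(\fb)_0$. There is an $\epsilon>0$ such that, for all large $k$, exactly one gauge orbit of solutions on $N_k$ meets the $\epsilon$-ball about $\gamma^-\#_k\gamma^+$. This solution is rigid, and its distance from the splice tends to zero as $k\to\infty$.
\end{lemma}

\begin{proof}
Choose functions $\varphi_\pm$ on $N_k$ with $\varphi_-^2+\varphi_+^2=1$. Require that $\varphi_-=1$ on $Z^-$ and the first third of $W_k$, that $\varphi_+=1$ on the last third and $Z^+$, and that their derivatives are $O(1/k)$. On the support of $\varphi_\pm$, the splice differs from $\gamma^\pm$ by $o(1)$ in $L^2_5$. Hence
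\[
\varphi_-Q_{\gamma^-}^{-1}\varphi_-+\varphi_+Q_{\gamma^+}^{-1}\varphi_+
\]
is a two-sided inverse for the operator at the splice, up to errors of norm $o(1)$. So that operator has a uniformly bounded inverse.

The splice solves the equations up to an error $o(1)$ in $L^2_4$. The estimates for the non-linear terms are uniform in $k$, because the geometry is uniformly bounded and the abstract perturbations are fixed. The inverse function theorem gives a unique solution in a ball of fixed radius in the Coulomb slice. It has index zero and lies at distance $o(1)$ from the splice.

The same patching applies to $\Delta+|\Phi|^2$. This operator is invertible on $N^\pm$, being positive with invertible models on the ends. So its inverse at the splice is uniformly bounded. By the inverse function theorem again, any configuration in a smaller ball of fixed radius can be moved into the above slice by a small gauge transformation. This proves uniqueness.
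\end{proof}

After adding finite-dimensional spaces to cover the cokernels, the same patching argument shows that the index of any splice is the sum of the indices of its two halves, for large $k$.

\begin{lemma}\label{compact}
Let $\gamma_n\in\M_{k_n}(\fa,\fb)_0$ with $k_n\to\infty$. After passing to a subsequence and applying gauge transformations, there are $\gamma^-\in\M^-(\fa)_0$ and $\gamma^+\in\M^+(\fb)_0$ with
\[
\|\gamma_n-\gamma^-\#_{k_n}\gamma^+\|_{L^2_5(N_{k_n})}\to0 .
\]
\end{lemma}

\begin{proof}
Proposition \ref{global} bounds the analytic energy on every compact subset of $N^\pm$, and the drop $\mathcal D$ along the cylinders, uniformly in $n$. The compactness theorems of \cite[Sections 16 and 24.5--24.6]{KM} then give a subsequence that converges, modulo gauge, to solutions $\gamma^\pm$ on compact subsets of $N^\pm$. On the cylinders it may also break off trajectories from $\fa$ to some $\fa'$ and from some $\fb'$ to $\fb$.

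Use the gauge $\alpha>0$ on the region of Lemma \ref{decay}. This gauge transformation has a logarithm, since the region has $b_1=0$, and so it extends over $N_{k_n}$. The bound in Lemma \ref{decay} is independent of $k$. It shows that $\gamma^-\in\M^-(\fa')$ and $\gamma^+\in\M^+(\fb')$. It also improves convergence on compact sets to
\[
\|\gamma_n-\gamma^-\#_{k_n}\gamma^+\|_{L^2_5(N^0_{k_n})}\to0 .
\]

By additivity, the indices of $\gamma^-$, of $\gamma^+$ and of the broken-off trajectories sum to zero. By regularity the first two are non-negative, and each non-constant trajectory has index at least $1$. So no breaking occurs, and $\gamma^\pm$ have index zero. In the absence of breaking, convergence on the cylinders holds in $L^2_5$ as well \cite[Section 13]{KM}.
\end{proof}

\begin{proposition}\label{product}
The set $\M^-(\fa)_0\times\M^+(\fb)_0$ is finite. For all large $k$, gluing is a bijection
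\[
\M^-(\fa)_0\times\M^+(\fb)_0\to\M_k(\fa,\fb)_0 .
\]
\end{proposition}

\begin{proof}
Suppose there were infinitely many distinct pairs $\pi_n$. Choose $k_n\to\infty$ so large that the tails discarded in splicing $\pi_n$, and the distance from the splice to the glued solution, are less than $1/n$. By Lemma \ref{compact}, a subsequence of the $\pi_n$ then converges in $\M^-(\fa)_0\times\M^+(\fb)_0$. This is impossible, since that space is discrete.

Lemma \ref{glue} therefore defines the map for all large $k$. Distinct pairs have distinct restrictions to some compact set, so the map is injective for large $k$. If it failed to be surjective for infinitely many $k$, Lemma \ref{compact} would contradict the uniqueness in Lemma \ref{glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{constraint} (2)]
Since $b_1(W)=0$, the cycle $\eta$ in either boundary component bounds a real 2-chain in $W$. By \ref{F1}, we may compute $r_k$ with $\nu=\nu^-+\nu^+$, where $\nu^-\subset Z^-\cup W^1$ and $\nu^+\subset W^k\cup Z^+$ are fixed. By Stokes' theorem, $\nu^\pm(\gamma)$ is unchanged when $\gamma$ is changed by an $L^2_5$ section. So the solution glued from $(\gamma^-,\gamma^+)$ has weight $t^{\nu^-(\gamma^-)}t^{\nu^+(\gamma^+)}$.

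If all the products in Proposition \ref{product} are empty, the matrix \eqref{matrix} is zero for large $k$. Otherwise every set $\M^\pm(\cdot)_0$ is finite, and for large $k$
\[
m(\fa,\fb)=\Big(\sum_{\gamma^-\in\M^-(\fa)_0}t^{\nu^-(\gamma^-)}\Big)\Big(\sum_{\gamma^+\in\M^+(\fb)_0}t^{\nu^+(\gamma^+)}\Big)
\]
for all $\fa$ and $\fb$. This matrix has rank at most one, and so does the map it induces on homology.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

We return to the manifolds of Section \ref{construction}.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Lemma \ref{topology}. If $K$ is fibered, then $X_K$ is a symplectic sum of $X$ and $S^1\times S^3_0(K)$, as in \cite{FS}. Conversely, let $\omega$ be a symplectic form on $X_K$. The unknot is fibered, so we may assume that $g\geq1$.

\Step{1} The form $\omega$ induces the given orientation. Indeed, $-X_K$ has $b^+>1$ and contains the sphere $R_1$, which there has square $+2$. Its Seiberg--Witten invariants therefore vanish. By Taubes \cite{Ta94}, the canonical \spinc structure of a closed symplectic 4-manifold with $b^+>1$ has invariant $\pm1$.

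\Step{2} We identify $\s_\omega$. The classes $T,T_1,T_2$ are linearly independent, as one sees by pairing them with $\Sigma$ and the images of the spheres $S_j$. A small perturbation of $\omega$ does not change $\s_\omega$, so we may assume that $[\omega]$ is non-zero on each of the three tori. Orient them so that it is negative on each, and let $\s_+$ and $\eta$ be defined by these orientations.

By \cite{Ta94} and \eqref{SW},
\[
c_1(\s_\omega)=2n_0T+2n_1T_1+2n_2T_2,\qquad |n_0|\leq g,\quad|n_1|,|n_2|\leq1 .
\]
By Theorem \ref{iso} and Proposition \ref{detect}, $r_k(\s_+,\eta)>0$ for all $k\geq2$. Since $W$ is simply connected, Theorem \ref{constraint} (1) applies and gives
\[
(g-n_0)\,T\cdot[\omega]+(1-n_1)\,T_1\cdot[\omega]+(1-n_2)\,T_2\cdot[\omega]\geq0 .
\]
No term on the left is positive, so each is zero. Thus $n_0=g$ and $n_1=n_2=1$, which means that $\s_\omega=\s_+$.

\Step{3} In particular, $\s_\omega|_Y=\ft$ is non-torsion. For large $k$, Theorem \ref{iso} and Theorem \ref{constraint} (2) give
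\[
\dim_\Lambda H=r_k(\s_\omega,\eta)\leq1 .
\]
By Proposition \ref{detect}, $K$ is fibered.
\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
The symmetrized Alexander polynomial of a fibered knot has degree equal to the genus. So $K$ is not fibered, and $X_K$ is not symplectic.

The torus $T$ carries the generator of $\pi_1(X)=\Z$. Hence each connected finite cover of $X_K$ is obtained from the corresponding cover of $X$ by a single knot surgery with the same knot $K$. The degree-one map from $S^3\setminus N(K)$ to the solid torus identifies the homology of the two covers. Since $\Delta_K=1$, the relative invariants of $S^1\times(S^3\setminus N(K))$ and $T^2\times D^2$ agree \cite{MT}. By the product formula \cite{Ta01}, so do the invariants of the covers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unknot}]
Surgery with the unknot returns $X$. If $X_K$ is diffeomorphic to $X$, then $K$ is fibered by Theorem \ref{main}. By \eqref{SW}, the number of basic classes of $X_K$ is nine times the number of non-zero coefficients of $\Delta_K$. Hence $\Delta_K=1$, and $K$ has genus zero.
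\end{proof}

\end{document}
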